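\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\divisor}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
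\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Exact arithmetic rank bounds]{Exact arithmetic rank bounds for abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baril Boudreau, Gillibert and Levin have bounded the rank of an abelian variety over the function field of a curve by means of $\ell$-descent. We prove that, when the constant field is a number field, their bound is equal to the rank for every large prime $\ell$. For parameters of bounded degree in an algebraic family, it is enough that $\ell$ exceed a fixed power of the height. Equality then persists over every extension of the constant field of degree at most $\ell-2$, and this range of degrees is best possible. The proof is a transcendence argument on $\ell$-coverings.
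\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a smooth projective geometrically integral curve of genus $g_B$ over a perfect field $k$, and let $A$ be an abelian variety over $k(B)$ with zero $k(B)/k$-trace and conductor $\mathfrak f_A$. The classical upper bound for its rank, due to Ogg, Shafarevich and Grothendieck (see \cite{Ray}), is
\begin{equation}\label{eq:geom}
\rk_\Z A(k(B))\le 2\dim(A)\,(2g_B-2)+\deg(\mathfrak f_A).
\end{equation}
It does not see the constant field, and Ulmer \cite[\S9]{Ulm} asked for bounds that do. Such bounds were found by Gillibert and Levin \cite{GL} for elliptic curves, and by Baril Boudreau, Gillibert and Levin in every dimension. Write $\A\to B$ for the N\'eron model of $A$ and $\Phi$ for its sheaf of components. By \cite[Theorem~1.1]{BGL}, for each prime $\ell$ invertible in $k$,
\begin{equation}\label{eq:arith}
\rk_\Z A(k(B))\le \dim_{\F_\ell}H^1(B,\A[\ell])+\dim_{\F_\ell}H^0(B,\Phi/\ell\Phi).
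\end{equation}
The same theorem shows that \eqref{eq:arith} refines \eqref{eq:geom} if neither $A$ nor its dual has a point of order $\ell$ over $\kbar(B)$.

This leaves open how much is lost in \eqref{eq:arith}. Over $\overline{\Q}$ there can be a loss at every prime: for an elliptic surface of geometric genus $p_g$ it is at least $2p_g$. We show that over a number field nothing is lost once $\ell$ is large, and we say how large $\ell$ has to be.

By a \emph{family} we mean a locally closed subvariety $S$ of a projective space over $\Q$, a smooth projective curve $\mathcal B\to S$ with geometrically connected fibers, and a projective abelian scheme over an open subset of $\mathcal B$ which meets every fiber. A closed point $s\in S$ has a residue field $\Q(s)$ and an absolute multiplicative height $H(s)$. It defines an abelian variety $A_s$ over the function field of $\mathcal B_s$.

\begin{theorem}\label{thm:main}
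(i) For every family and every $n\ge1$ there is a constant $c$ with the following property. Let $s\in S$ be a closed point whose residue field $k$ has degree at most $n$. Put $B=\mathcal B_s$ and $A=A_s$, and assume that $A$ has zero trace. Let $\ell$ be a prime and $k'/k$ a field extension such that
$$
\ell>(2H(s))^c\qquad\text{and}\qquad [k':k]\le \ell-2 .
$$
Then \eqref{eq:arith} is an equality over $k'$. More precisely, $\Phi/\ell\Phi=0$ and
\begin{equation}\label{eq:exact}
\rk_\Z A(k'(B))=\dim_{\F_\ell}H^1(B_{k'},\A[\ell]).
\end{equation}

(ii) The statement becomes false if $\ell-2$ is replaced by $\ell-1$.
\end{theorem}

One may take $S=\Spec k$. Thus, for every abelian variety with zero trace over the function field of a curve over a number field, \eqref{eq:arith} is an equality for all but finitely many $\ell$. There is no hypothesis on monodromy, endomorphisms or reduction. Taking for $S$ a space of coefficients gives the following special case.

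\begin{corollary}
Let $f\in\Z[t,x]$ have total degree at most $e$ and coefficients of absolute value at most $H$. Suppose that $f$ is separable of degree at least $3$ in $x$, and that the Jacobian $J$ of $y^2=f(t,x)$ has zero trace. Let $\J$ be its N\'eron model. Then
$$
\rk_\Z J(k'(t))=\dim_{\F_\ell}H^1(\PP^1_{k'},\J[\ell])
$$
for every prime $\ell>(2H)^{c(e)}$ and every number field $k'$ of degree at most $\ell-2$.
\end{corollary}

Over a fixed number field, equality for almost all $\ell$ was available in the following situations.
\begin{itemize}
\item If $A$ is isotrivial, it reduces to the Tate conjecture modulo $\ell$ for homomorphisms of abelian varieties, a consequence of Faltings' theorems \cite{Fal}. Masser and W\"ustholz \cite{MW} proved this for $\ell$ beyond a power of the logarithmic height.
\item If $A$ is the Jacobian of a fibered surface $X$, it holds when $\Br(X_{\kbar})$ has finitely many Galois invariants. Skorobogatov and Zarhin \cite{SZ} proved this finiteness for abelian varieties and K3 surfaces, and asked about it in general. See \cite{Qin} for the link between Brauer and Tate-Shafarevich groups of fibrations.
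\end{itemize}
In the second setting, equality at one prime $\ell$ implies the $\ell$-adic Tate conjecture for divisors on $X$ (Remark~\ref{rem:tate}). That conjecture is not assumed here.

We do not reach a threshold polynomial in $\log H(s)$, which the isotrivial case suggests, and we do not compute $c$. We prove nothing over finite fields, where equality would imply the conjecture of Birch and Swinnerton-Dyer for $A$.

Here is the idea of the proof, for $B=\PP^1$. A class in $H^1(B,\A[\ell])$ defines a torsor $P$ under $A$, which we must show to be trivial. The product of $P$ with its pullback by $t\mapsto2t$ contains a diagonal $W$ in its fiber at $t=0$. We construct a theta function of small height vanishing to high order along $W$. If $\ell$ is large, a suitable multiple of the class is topologically small, and the product then has an almost flat holomorphic section through $W$ over a large disc. The theta function is very small near this section. An arithmetic argument turns this into a point of high multiplicity, and such a point forces $P$ to be trivial.

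The general pattern is that of the transcendence proofs of isogeny theorems by the Chudnovskys \cite{CC} and Bost \cite{Bos}, and of Masser's work on small points \cite{Mas}. The use of multiplier ideals for zero estimates goes back to Demailly, see \cite{ELN}. The analysis at $\ell$ rests on work of Bright and Newton \cite{BN}. The passage from $k$ to $k'$ follows Serre's method of tame inertia characters \cite{Ser}.

\section{Proofs}

Cohomology is \'etale cohomology, $G_k$ is the absolute Galois group of $k$, and $\C_\infty=\C$. We fix the family and the integer $n$. The letter $C$ denotes positive integers which depend only on these and on the choices made in \S\ref{ss:red}; its value may change at each occurrence. \emph{Bounded} means at most $C$. In particular, $C$ never depends on $s$ or $\ell$.

\subsection{$\ell$-descent and reduction to the projective line}\label{ss:red}

We say that $A$ satisfies $(\mathrm P_\ell)$ over $k$ if the map
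$$
H^1(B,\A[\ell])\longrightarrow H^1(k(B),A)
$$
is zero.

\begin{lemma}\label{lem:kummer}
Let $A$ have zero trace and satisfy $(\mathrm P_\ell)$ over $k$. If $\Phi/\ell\Phi=0$ and $A(k(B))[\ell]=0$, then $\rk_\Z A(k(B))=\dim_{\F_\ell}H^1(B,\A[\ell])$.
\end{lemma}

\begin{proof}
Multiplication by $\ell$ is surjective on the \'etale sheaf $\A$. This sheaf is the direct image of its generic fiber, so $H^1(B,\A)$ injects into $H^1(k(B),A)$. Hence the Kummer map $A(k(B))/\ell\to H^1(B,\A[\ell])$ is bijective.
\end{proof}

The sheaf $\A[\ell]$ is also the direct image of its generic fiber. So $(\mathrm P_\ell)$ is compatible with products, with isogenies of degree prime to $\ell$, and with Weil restriction along a finite map of curves. By corestriction, it descends through constant extensions of degree prime to $\ell$.

By noetherian induction we may assume $S$ integral, and it suffices to treat the points of a dense open subset. We may also pass to a finite \'etale cover of such a subset. Indeed, a point $s_1$ above $s$ has bounded degree, and a fixed regular function on the cover has height at most $(2H(s))^C$ at $s_1$. A compositum of $k'$ and $\Q(s_1)$ has degree at most $\ell-2$ over $\Q(s_1)$ and bounded degree over $k'$. We may therefore spread out any construction made over an algebraic closure $\Omega$ of $\Q(S)$.

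If the generic member has nonzero trace, so do all members over a dense open subset, and there is nothing to prove. Assume that it has zero trace. After shrinking $S$, the family is topologically locally trivial. The geometric component groups of $A_s$ and the torsion subgroup of $A_s(\kbar(B))$ depend only on the monodromy action on integral homology, so their orders are bounded. By Lemma~\ref{lem:kummer}, it remains to prove $(\mathrm P_\ell)$ over $k'$. By Weil restriction and isogeny, we may assume that $B=\PP^1$ and that the generic member $A$ is simple over $\Omega(t)$, of dimension $g\ge1$, with zero trace.

A smooth projective model of $A$ over $\PP^1_\Omega$ has no nonzero regular $1$-form, since the trace is zero. Cut it by $g-1$ general hypersurfaces of large degree containing the zero section. This gives a smooth fibered surface with a section. By the Lefschetz theorem, this surface has no nonzero regular $1$-form, and the Jacobian of its generic fiber surjects onto $A$.

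Choose $t$ so that this fibration and $A$ have good reduction at $t=0$. The set of bad places of $A$ in the affine line is not empty, since otherwise all torsion points would be rational. Hence it is not stable under $t\mapsto2t$, and $A$ is not isogenous to its pullback $A^\flat$ by this map. Spreading out, we arrive at the following setting.
\begin{enumerate}
\item $S=\Spec(\OO\otimes\Q)$, where $\OO=\Z[y_1,\dots,y_h]$ is a finitely generated domain in which $30$ is invertible. We have $\Delta=\prod(t-\sigma_i)$, where the $\sigma_i$ and their differences are units of $\OO$, and we put $\U=\Spec\OO[t,1/\Delta]$.
\item $A$ and $A^\flat$ are abelian schemes over $\U$. Over $\Omega(t)$ they are simple and not isogenous. We put $V=A\times_\U A^\flat$ and $d=2g$. At $t=0$ the two factors coincide, and $W_0$ denotes the diagonal.
\item $L$ is a symmetric rigidified line bundle on $V$, with sections $T_0,\dots,T_q$ embedding $V$ in $\PP^q_\U$. On the zero section, $T_0$ is the rigidification and the other $T_i$ vanish. The functions $z_i=T_i/T_0$, $1\le i\le d$, are relative coordinates along the zero section, in which $W_0$ is given by $t=z_1=\dots=z_g=0$. The dual invariant vector fields $\partial_1,\dots,\partial_d$ trivialize $\Lie V$.
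\item $X$ is a smooth projective $\OO$-scheme whose fibers are geometrically integral surfaces without nonzero regular $1$-forms. It has a morphism $f:X\to\PP^1_\OO$ with a section, which over $\U$ is smooth with connected fibers and Jacobian $J$. There are homomorphisms $A\to J\to A$ whose composite is a nonzero integer.
\end{enumerate}

Let $k$ be a number field and $s\in S(k)$. Let $\A$ and $\J$ be the N\'eron models of $A_s$ and $J_s$ over $\PP^1_k$. As above, their torsion and component groups are bounded. For $\ell>C$, \cite[9.5, Theorem~4]{BLR} therefore shows that
\begin{equation}\label{eq:summand}
\A[\ell]\text{ is a direct summand of }\J[\ell]=R^1f_{s*}\mu_\ell ,
\end{equation}
and the Hochschild-Serre spectral sequence gives, as in \cite{BGL},
\begin{equation}\label{eq:inv}
H^1(\PP^1_{k},\A[\ell])=H^1(\PP^1_{\kbar},\A[\ell])^{G_k}.
\end{equation}

We call an integer $N\ge2$ a \emph{size} of $s$ if the $Ny_j(s)$ are algebraic integers and all conjugates of the $y_j(s)$ have modulus at most $N$. A point of bounded degree has a size $N\le(2H(s))^C$. Theorem~\ref{thm:main}~(i) will follow from two propositions.

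\begin{proposition}\label{prop:bounded}
There is a dense open subset $S'\subset S$ with the following property. If $[k:\Q]\le n$, if $s\in S'(k)$ has size $N$, and if $\ell>N^C$, then $A_s$ satisfies $(\mathrm P_\ell)$ over $k$.
\end{proposition}

\begin{proposition}\label{prop:orbit}
Let $s\in S$ be a closed point of size $N$ whose residue field $k$ has degree at most $n$, and let $\ell>N^C$. If an element of $H^1(\PP^1_{\kbar},\A[\ell])$ has at most $\ell-2$ conjugates over $k$, then the number of its conjugates is bounded.
\end{proposition}

\subsection{Local estimates}

For $p\le\infty$ and $u=(s,t)\in\U(\C_p)$, put
$$
\Lambda(u)=\max(1,|y_1|,\dots,|y_h|,|t|,|\Delta|^{-1}),
$$
multiplied by $2$ if $p=\infty$. We give $L$ its canonical metric $\|\cdot\|$, for which $[2]^*L\simeq L^4$ is an isometry. For $p=\infty$, we write $|\cdot|$ for the Euclidean norm on $\Lie V_u=\C^d$, and $\|\cdot\|$ for the norm given by the Riemann form of $L$. On $\PP^q(\C)$, $\dist$ is the sine of the angle between two lines.

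\begin{lemma}\label{lem:local}
Let $x\in V_u(\C_p)$ and $\Lambda=\Lambda(u)$. Choose $i$ with $|T_i(x)|$ maximal, and call the $T_j/T_i$ the affine coordinates.
\begin{enumerate}
\item[(i)] We have $\Lambda^{-C}\le\|T_i(x)\|\le\Lambda^C$.
\item[(ii)] Near $x$, the total space $V_s$ is an analytic graph over an open polydisc of radius $\Lambda^{-C}$ in $t$ and $d$ of the affine coordinates. On this graph the affine coordinates are at most $1$ (at most $2$ if $p=\infty$). The matrices which express the $d$ coordinate vector fields in terms of the $\partial_j$, and conversely, are at most $\Lambda^C$. If $x=0$, one may use $z_1,\dots,z_d$. If $15x=0$, then $V_s[15]$ is likewise a graph over a disc in $t$.
\item[(iii)] Let $p=\infty$. Any $x'\in V_u$ with $\dist(x,x')\le\Lambda^{-C}$ has the form $x+\exp\xi$ with $|\xi|\le\Lambda^C\dist(x,x')$. The two norms on $\Lie V_u$ differ by a factor at most $\Lambda^C$. The period lattice has a basis of vectors of length at most $\Lambda^C$.
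\end{enumerate}
\end{lemma}

\begin{proof}
A regular function on $\{T_i\ne0\}\subset V$ is a polynomial over $\Z$ in the $y_j$, $t$, $\Delta^{-1}$ and the affine coordinates. So a fixed such function is at most $\Lambda^C$ at $x$. Consequently, if finitely many fixed functions generate the unit ideal, one of them is at least $\Lambda^{-C}$ at $x$.

Applied to the functions $[2]^*T_j/T_i^4$, this gives (i) by Tate's limiting argument. Applied to the Jacobian minors of a system of equations for $V$ or $V[15]$, it provides a minor of absolute value at least $\Lambda^{-C}$. The implicit function theorem then gives the graph in (ii). For finite $p$, the graph is given by power series with integral coefficients in the rescaled variables, defined over any complete field containing the data. The first remark also bounds the $\partial_j$ and the dual invariant forms in the affine coordinates. This proves (ii).

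Let $p=\infty$. By uniqueness in the implicit function theorem, the graph contains all points of $V_u$ within $\Lambda^{-C}$ of $x$. Integrating the invariant forms on it gives the first claim of (iii), and shows that nonzero periods have length at least $\Lambda^{-C}$. The Euclidean covolume of the period lattice is the integral of the invariant volume form. It is at most $\Lambda^C$, because the Fubini-Study volume of $V_u$ is constant. Minkowski's theorem now gives the basis. The Riemann form is the average of the translates of the Fubini-Study form, so $\|\xi\|\le\Lambda^C|\xi|$. The covolume for $\|\cdot\|$ is constant, so the Riemann form has determinant at least $\Lambda^{-C}$. The opposite inequality follows.
\end{proof}

\subsection{The torsor over $p$-adic discs}

Until the end of \S\ref{ss:zero} we fix a field $k$ of degree at most $n$, a point $s\in S(k)$ of size $N$, a prime $\ell>N^C$ and a class $\alpha\in H^1(\PP^1_k,\A[\ell])$. We drop $s$ from the notation when no confusion can arise. Put $N_p=|N|_p^{-1}$ for finite $p$, and $N_\infty=N$. For every embedding $k\to\C_p$, we have $\Lambda\le N_p^C$ on a disc $|t|<N_p^{-C}$.

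Over $\U_s$, the class $\alpha$ defines a torsor $P$ under $A$. Together with its pullback by $t\mapsto2t$, it defines a torsor $Z$ under $V[\ell]$. The induced torsor under $V$ is $Q=P\times P^\flat$. It comes with a finite \'etale map $\nu:Q\to V$ of degree $\ell^{2d}$ such that $\nu(x+y)=\nu(x)+\ell y$ and $Z=\nu^{-1}(0)$. The fiber of $Q$ at $t=0$ contains the diagonal $W$, a torsor under $W_0$ defined over $k$.

A local section of $Z$ identifies $Q$ with $V$ and $\nu$ with $[\ell]$. It therefore identifies $\nu^*L$ isometrically with $L^{\ell^2}$.

\begin{lemma}\label{lem:disc}
Let $p$ be a prime, fix an embedding $\kbar\to\C_p$, and let $w\in Z(\kbar)$ lie above $t=0$. There is a finite extension $E$ of the completion of $\Q_p^{\mathrm{nr}}$ such that, with $\RR=\OO_E[[t/N^C]]$:
\begin{enumerate}
\item[(i)] if $p\ne\ell$, then $w$ extends to a section $\tau\in Z(\RR[1/p])$;
\item[(ii)] if $p=\ell$, then $w$ extends to a section $\tau\in Q(\RR[1/p])$ with $\nu(\tau)\in V(\RR)$.
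\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:local}~(ii), we can arrange that $V$ is an abelian scheme with constant $15$-torsion over $\RR[1/p]$. By Raynaud's criterion \cite[IX, 4.7]{SGA}, it is semistable at the height one prime of $\RR$ containing $p$. The inertia group at this prime acts unipotently on $V[\ell]$, so it acts on $Z$ through an $\ell$-group. By Abhyankar's lemma, $Z$ becomes unramified there after enlarging $E$. By purity it extends to a finite \'etale cover of the strictly henselian ring $\RR$, and so it splits.

(ii) Here $\ell\nmid N$. So $\RR=\OO_E[[t]]$, the surface $X$ has good reduction, and $V$ is an abelian scheme over $\RR$. By \eqref{eq:summand}, $\alpha$ gives a class in $H^1(\PP^1_k,R^1f_*\mu_\ell)$. Since $f$ has a section, this class lifts to $H^2(X,\mu_\ell)$ in the Leray spectral sequence. Let $\beta\in\Br(X)[\ell]$ be the image of a lift. The restriction of $\beta$ to the generic fiber of $f$ maps to the image of $[P]$ in $H^1(k(t),J)$.

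We use two facts about a smooth proper scheme $\mathcal X$ with geometrically integral fibers over the integers of a finite extension of $\Q_\ell$.

First, suppose that the absolute ramification index is less than $\ell-1$ and that the special fiber has no nonzero regular $1$-form. Then every $\ell$-torsion Brauer class on the generic fiber has Swan conductor zero \cite[proof of Theorem~D]{BN}. (The conductor $a$ is less than $\ell$. If it were positive, the refined Swan conductor would be a nonzero pair of regular forms $(\omega_2,\omega_1)$ on the special fiber with $d\omega_1=a\,\omega_2$.)

Second, a class with Swan conductor zero and trivial residue comes from $\Br(\mathcal X)$; see \cite[Theorem~A\,(1)]{BN} and \cite[Theorem~1.1.3]{SS}.

The residue of $\beta$ is killed by an extension of ramification index $\ell$. So for suitable $E$, the class $\beta$ extends to the smooth model of $X$ over $\OO_E$. Pull it back to the smooth projective curve over $\RR$ defined by $f$. There it is trivial. Indeed, it is represented by an Azumaya algebra, which splits on the closed fiber by Tsen's theorem. The splitting lifts to all orders because $H^2(\OO)$ vanishes on a curve, and it algebraizes by Grothendieck's existence theorem.

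Thus $P$ has a point over $\Frac\RR$. Substituting $2t$ for $t$, so does $P^\flat$, and hence so does $Q$. Such a point extends over the Dedekind ring $\RR[1/p]$. Evaluation $V(\RR)\to V(\OO_E)=V(E)$ at $t=0$ is surjective by smoothness, so we may translate this section to pass through $w$. Finally, $V(\RR[1/p])=V(\RR)$ because $\RR$ is regular \cite[8.4, Corollary~6]{BLR}.
\end{proof}

\subsection{The auxiliary section}

Put $C_0=(L^g\cdot W_0)$, and fix $\delta\in(0,1)$ with $(\delta C_0)^g\le 1/(16\,d!)$. Let $m$ be an integer which is large in terms of all the data, including $s$, $\ell$ and $\alpha$, and put
$$
D=\ell^2m .
$$
We also write $T_i$ for $\nu^*T_i$. The function field of $Q$ has degree at least $\ell^{2d}$ over $k(t,z_1,\dots,z_d)$. Clearing denominators, we find $\ell^{2d}$ rational sections $\theta_j$ of some $\nu^*L^{m_0}$ which are linearly independent over $k[t,T_0,\dots,T_d]$ and integral over $\OO_k[t,T_0,\dots,T_d]$. They are regular, since $Q$ is normal. Let $\FF\subset H^0(Q,\nu^*L^m)$ be the free $\OO_k$-module with basis
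$$
\theta_j\,t^a\,T_0^{i_0}\cdots T_d^{i_d},\qquad 0\le a\le\delta D/4,\qquad i_0+\dots+i_d=m-m_0 .
$$
Its rank is asymptotic to $\delta D^{d+1}/(4\,d!)$ as $m\to\infty$.

For $F\in\FF\otimes\R$, let $|F|$ be the sum of the moduli of its coefficients at all complex embeddings of $k$. The equations of integral dependence of the $\theta_j$ do not depend on $m$. So for large $m$, Lemma~\ref{lem:local}~(i) gives, at every $x\in Q(\C)$ above $t$,
\begin{equation}\label{eq:growth}
\|F(x)\|\le |F|\,\max(1,|t|)^{\delta D/4}\,\Lambda(s,t)^{Cm}.
\end{equation}
For $F\in\FF$ the same bound holds on $Q(\C_p)$ for every finite $p$, without the factor $|F|$.

\begin{lemma}\label{lem:siegel}
There is a nonzero $F\in\FF$ with $|F|\le N^{CD}$ which vanishes to order at least $\delta D$ along $W$ in the total space $Q$.
\end{lemma}

\begin{proof}
Let $\FF'\subset\FF$ be the submodule defined by the vanishing condition. Fix $w\in(W\cap Z)(\kbar)$. Let $\e(t,z)$ be the formal point of $V$ near the origin with coordinates $(t,z)$. Write $z=(z',z'')$, where $z'=(z_1,\dots,z_g)$. For a formal section $\tau(t)$ of $Q$ through $w$, over any field containing $k(w)$, put
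$$
F_\tau(t,z)=(F/T_0^m)\bigl(\tau(t)+\e(t,z)\bigr).
$$
In these coordinates $W$ is given by $t=z'=0$.

Order the monomials $t^az'^Iz''^J$ lexicographically by $(a+|I|,\,a,\,|J|,\,I,\,J)$. For $F\ne0$, consider the first monomial occurring in $F_\tau$, and its coefficient $c(F)$. Neither depends on $\tau$. Indeed, changing $\tau$ amounts to a substitution $z\mapsto z+t(\cdots)$, and this adds to each monomial only later ones. Taking for $\tau$ the section of $Z$, we see that $c(F)\in k(w)^\times$. Note also that $c(F)$ is unchanged if $F_\tau$ is multiplied by a series with constant term $1$.

In the first monomial, $a+|I|$ is the order of $F$ along $W$. The leading form of $F$ along $W$, divided by $t^a$ and reduced modulo $t$, is a nonzero section of $\mathrm{Sym}^{|I|}\mathcal N\otimes\nu^*L^m$ on $W$. Here $\mathcal N$ is the conormal bundle of $W$ in its fiber, which is trivial. This section vanishes to order $|J|$ at $w$. Since $(W,\nu^*L^m)\simeq(W_0,L^D)$ over $\kbar$, we get $|J|\le C_0D$. Counting the possible first monomials in $\FF\otimes\kbar$, we obtain
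$$
\rk_{\OO_k}(\FF/\FF')\le(\delta D+1)^{g+1}(C_0D+1)^g\le\tfrac12\rk_{\OO_k}\FF .
$$

We claim that
\begin{equation}\label{eq:sep}
|F-F'|\ge N^{-CD}\qquad\text{for all }F\in\FF\setminus\FF',\ F'\in\FF'\otimes\R .
\end{equation}
The first monomial of $F$ has degree at most $(1+C_0)D$. We estimate $c(F)$ at each embedding $k(w)\to\C_p$.

Suppose that $p$ is finite and $p\ne\ell$. The section of Lemma~\ref{lem:disc}~(i) turns $F$ into a section of $L^D$ on $V$ over a disc. Its quotient by $T_0^D$, with $T_0$ now taken on $V$, differs from $F_\tau$ by a factor with constant term $1$. By \eqref{eq:growth} and Lemma~\ref{lem:local}, this quotient is at most $N_p^{CD}$ on a polydisc of radius $N_p^{-C}$ in $(t,z)$. Cauchy's inequality gives $|c(F)|\le N_p^{CD}$.

Suppose that $p=\ell$, and take $\tau$ from Lemma~\ref{lem:disc}~(ii). Then $\nu(\tau+\e)$ lies in $V(\OO_E[[t,z]])$ and passes through the origin. So $\|T_0\|=1$ and $\|F\|\le1$ on the open unit polydisc, and $|c(F)|\le1$.

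Suppose that $p=\infty$. Then $Z$ splits over a disc of radius $N^{-C}$. Since $c(F)=c(F-F')$, the first argument gives $|c(F)|\le|F-F'|\,N^{CD}$. The product formula now proves \eqref{eq:sep}.

Let $\varrho=\rk_\Z\FF$, and take the $\Z$-basis of $\FF$ obtained from a fixed basis of $\OO_k$. There are $(Y+1)^\varrho$ elements with coordinates in $[0,Y]$, each of norm at most $c_k\varrho Y$, where $c_k$ does not depend on $m$. By \eqref{eq:sep} and a comparison of volumes, they have at most $(1+2c_k\varrho YN^{CD})^{\varrho/2}$ images in $\FF/\FF'$. For $Y=N^{2CD}$ and $m$ large, two of them have the same image. Their difference is the required $F$.
\end{proof}

\subsection{A Schwarz lemma}

Fix $C_1\le C$ such that all conjugates of the $\sigma_i(s)$ have modulus at least $2N^{-C_1}$. We normalize $dd^c$ so that $dd^c\log|t|$ is the unit mass at $0$.

\begin{lemma}\label{lem:schwarz}
There is a constant $\gamma\in(0,1)$, depending on the same data as $C$, with the following property. Let $0<\rho<1$ and $\ell>(N/\rho)^C$. After multiplying $\alpha$ by a suitable integer prime to $\ell$, let $F$ be as in Lemma~\ref{lem:siegel}. Fix any embedding $k\to\C$ and any $t_0\in\C$ with $|t_0|=N^{-C_1}$, and identify $Q_{t_0}$ with $V_{t_0}$ by any point of $Z$. Then there is $x_0\in V_{t_0}(\C)$ such that
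\begin{equation}\label{eq:small}
\|F(x)\|\le N^{CD}\max(\rho,\dist(x,x_0))^{2\gamma D}\qquad\text{for all }x\in V_{t_0}(\C).
\end{equation}
The constants do not depend on $\rho$.
\end{lemma}

\begin{proof}
For a given embedding, let $\Sigma\subset\C$ be the set of zeros of $\Delta$. Put $R=N^C/\rho$, with $C$ so large that $\Sigma$ lies in $|t|\le\rho R/2$.

\emph{Step 1: curvature.} Call a local section $\lambda$ of $\Lie V$ \emph{flat} if it is a linear combination of periods with constant real coefficients. Such a section is holomorphic. The Schwarz lemma for maps from a disc to Siegel space gives
\begin{equation}\label{eq:pick}
\bigl|d\log\|\lambda\|\bigr|\le C\sum_{\sigma\in\Sigma}\frac{|dt|}{|t-\sigma|}.
\end{equation}
By Lemma~\ref{lem:local}~(iii) and Cauchy's inequality, it follows that $|\lambda'|\le\Lambda^C|\lambda|$.

The curvature $\omega$ of the canonical metric on the total space of $V$ is the Betti form, as one sees from the formula for the norm of a theta function. It restricts to the Riemann form on the fibers, and the sections $\exp\lambda$ with $\lambda$ flat are tangent to its kernel. So if $\xi(t)$ is holomorphic, the value of $(\exp\xi)^*\omega$ at $t$ is a constant multiple of $\|\xi'(t)-\lambda'(t)\|^2dd^c|t|^2$, where $\lambda$ is flat and $\lambda(t)=\xi(t)$. Hence there is a bounded integer $b$ such that, for $r\ge N$ and any holomorphic $\eta$ with values in $\C^d$,
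\begin{equation}\label{eq:betti}
(\exp\Delta^b\eta)^*\omega\le r^C(|\eta|^2+|\eta'|^2)\,dd^c|t|^2\qquad(|t|\le r,\ t\notin\Sigma).
\end{equation}
Fix a bounded $\kappa\ge1$ such that the right side is at most $r^{-2}dd^c|t|^2$ whenever $|\eta|,|\eta'|\le2r^{1-\kappa}$.

\emph{Step 2: choice of the multiple.} The points of $\Sigma\cup\{0\}$ are at distance at least $N^{-C}$ from each other. Choose parallel lines $l_i$, at distance at least $N^{-C}$ from these points, which cut $\C$ into strips containing one point each. (The two outer strips are half-planes.) The class $\alpha$ is locally trivial on all of $\PP^1$. So $Z$ has a section $\tau_i$ over the $i$-th strip minus $\Sigma$. In the strip containing $0$, we choose it to pass through $W$.

Along $l_i$ we have $\tau_{i+1}-\tau_i=\exp\lambda_i$, where $\lambda_i$ is flat and defined up to a period. Take the basis of periods of Lemma~\ref{lem:local}~(iii) at the point of $l_i$ nearest to $0$. By \eqref{eq:pick}, its continuation has length at most $R^C$ on the part $|t|\le3R$ of an $N^{-C}$-neighborhood of $l_i$.

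The coordinates of the $\lambda_i$ in these bases, for all $i$ and all embeddings of $k$, form a point of a real torus of bounded dimension. Multiplying $\alpha$ by an integer $a$, and pushing the $\tau_i$ forward, multiplies this point by $a$. By Dirichlet's theorem, any prescribed bound $R^{-C}$ for the coordinates can be reached with $1\le a\le R^{C'}$ for a bounded $C'$. By hypothesis, $a<\ell$. We replace $\alpha$ by $a\alpha$. The $\lambda_i$ can now be taken smaller than any prescribed bounded power of $1/R$ on these neighborhoods.

\emph{Step 3: holomorphic sections.} Let $\eta_0$ be the sum of the Cauchy integrals of $\Delta^{-b}\lambda_i$ along $l_i\cap\{|t|\le3R\}$, minus its value at $0$. We orient the lines so that $\eta_0$ jumps by $-\Delta^{-b}\lambda_i$ from the $i$-th strip to the next. By moving the paths slightly, we see that within $|t|\le R$ it extends holomorphically to each closed strip. With the choice made in Step~2, it satisfies $|\eta_0|,|\eta_0'|\le R^{-\kappa}$ there. For $\xi\in\C^d$, the sections
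$$
\Gamma_\xi=\tau_i+\exp\bigl(\Delta^b(\eta_0+t\xi)\bigr)
$$
glue to a holomorphic section of $Q$ over $\{|t|\le R\}\setminus\Sigma$, and $\Gamma_\xi(0)\in W$.

\emph{Step 4: the maximum principle.} Let $N^C\le r\le R$ and $|\xi|\le r^{-\kappa}$. With the constant $C$ of \eqref{eq:growth}, put
$$
\varphi(t)=\log\|F(\Gamma_\xi(t))\|+Cm\log|\Delta(t)|+D|t|^2/r^2-\delta D\log|t| .
$$
By \eqref{eq:betti}, $\varphi$ is subharmonic (or identically $-\infty$) on $|t|\le r$ outside $\Sigma\cup\{0\}$. It is bounded above near $\Sigma$ by \eqref{eq:growth}, and near $0$ by the vanishing of $F$ along $W$. So it is subharmonic on the whole disc. On $|t|=r$ we have
$$
\varphi\le CD\log N+(\delta D/4+Cm-\delta D)\log r\le CD\log N-\tfrac12\delta D\log r,
$$
because $m=D/\ell^2$ and $\ell$ is large. Therefore
$$
\|F(\Gamma_\xi(t_0))\|\le N^{CD}r^{-\delta D/2}.
$$

Put $x_0=\Gamma_0(t_0)$. By Lemma~\ref{lem:local}~(iii), every $x$ with $\dist(x,x_0)\le r^{-2\kappa}$ is of the form $\Gamma_\xi(t_0)$ with $|\xi|\le r^{-\kappa}$. Given $x$, take $r=\max(\rho,\dist(x,x_0))^{-1/(2\kappa)}$. If $r\ge N^C$, we obtain \eqref{eq:small} with $\gamma=\delta/(8\kappa)$. If not, \eqref{eq:small} follows from \eqref{eq:growth}.
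\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounded}}\label{ss:zero}

We use Zhang's inequalities \cite[Theorem~1.10]{Zha}. Let $\bar L$ be an ample line bundle with a semipositive adelic metric on a projective variety of dimension $d$ over a number field $k_1$. Then the normalized height
$$
h(\bar L)=\frac{\bar L^{d+1}}{(d+1)\,(L^d)\,[k_1:\Q]}
$$
is at least the infimum of the heights of algebraic points, and at most their essential minimum.

\begin{lemma}\label{lem:mult}
There is a bounded $C_2$ such that, if Lemma~\ref{lem:schwarz} is applied with $\rho=N^{-C_2}$, then $F$ has multiplicity greater than $\gamma D$ at some point of the geometric generic fiber of $Q$.
\end{lemma}

\begin{proof}
The points at which $F$, restricted to the fiber, has multiplicity greater than $\gamma D$ form a closed subset of $Q$. It suffices to show that this subset meets infinitely many fibers. We show that it meets the fiber at $t_0=\zeta N^{-C_1}$ for every root of unity $\zeta$. Suppose that it does not.

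Choose a totally complex number field $k_1\supset k(t_0)$ over which $Z_{t_0}$ has a point, and view $F$ as a section of $L^D$ on $V_{t_0}$. We write $\sum^*_v$ for a sum over the embeddings of $k_1$, or of a finite extension, in all the $\C_p$, divided by the degree of the field. The logarithmic heights of the $y_j(s)$, $t_0$ and $\Delta(t_0)$ are at most $C\log N$. Hence
$$
\textstyle\sum_v^*\log\Lambda_v\le C\log N .
$$

Let $\bar L$ be $L$ with the Fubini-Study metric at infinity and the standard metric of $\PP^q$ at finite places, and let $h$ be the associated height. By Lemma~\ref{lem:local}~(i), these metrics differ from the canonical ones by factors at most $\Lambda_v^C$. Torsion points therefore have height at most $C\log N$. They are dense, so $h(\bar L)\le C\log N$.

For each complex embedding $v$ of $k_1$, Lemma~\ref{lem:schwarz} gives a point $x_v$ satisfying \eqref{eq:small}. We choose these points compatibly with complex conjugation.

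Let $x\in V_{t_0}(\overline\Q)$, and let $\mu\le\gamma D$ be the multiplicity of $F$ at $x$. Choose a nonzero coefficient $c_x\in L^D_x$ of the leading form of $F$ at $x$, in the basis dual to $\partial_1,\dots,\partial_d$. At finite $v$, Cauchy's inequality in the chart of Lemma~\ref{lem:local}~(ii) gives $\|c_x\|_v\le\Lambda_v^{CD}$. At complex $v$, put $r_v=\max(\rho,\dist(x,x_v))$ and use a polydisc of radius $N^{-C}r_v$. Then \eqref{eq:small} gives $\|c_x\|_v\le N^{CD}r_v^{2\gamma D-\mu}\le N^{CD}r_v^{\gamma D}$. Computing $h(x)$ by means of $c_x$, we find
\begin{equation}\label{eq:liouville}
h(x)+\gamma\textstyle\sum^*_{v\mid\infty}\log r_v\ge-C\log N .
\end{equation}

At a complex $v$, take unitary coordinates on $\PP^q$ with $x_v=(1:0:\dots:0)$, and put
$$
\psi_v=\frac12\log\frac{\rho^2|T_0|^2+|T_1|^2+\dots+|T_q|^2}{|T_0|^2+|T_1|^2+\dots+|T_q|^2}.
$$
Then $\log r_v\le\psi_v(x)\le0$. If $\omega_0$ is the Fubini-Study form, then $\omega_v=\omega_0+dd^c\psi_v$ is the Fubini-Study form in the coordinates $\rho T_0,T_1,\dots,T_q$.

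Let $\bar L'$ be obtained from $\bar L$ by multiplying the metric at $v$ by $e^{-\gamma\psi_v}$. Its curvature $\omega'_v=(1-\gamma)\omega_0+\gamma\omega_v$ is positive. By \eqref{eq:liouville}, all algebraic points have $\bar L'$-height at least $-C\log N$. So $h(\bar L')\ge-C\log N$. On the other hand,
$$
(d+1)(L^d)\bigl(h(\bar L')-h(\bar L)\bigr)
=\sideset{}{^*}\sum_{v\mid\infty}\sum_{j=0}^d\int_{V_{t_0}}\gamma\psi_v\,\omega_v'^{\,j}\omega_0^{d-j}
\le\gamma^{d+1}\sideset{}{^*}\sum_{v\mid\infty}\int_{V_{t_0}}\psi_v\,\omega_v^d .
$$
On the ball $|T_1|^2+\dots+|T_q|^2\le\rho^2|T_0|^2$ we have $\psi_v\le\log(2\rho)$. This is the unit ball in the coordinates defining $\omega_v$, and $V_{t_0}$ passes through its center. By Lelong's inequality, the $\omega_v$-volume of $V_{t_0}$ in it is at least a positive constant depending only on $d$. We conclude that $\log(1/\rho)\le C\log N$, with $C$ independent of $\rho$. This is false if $C_2$ is large enough.
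\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
We first define $S'$. Consider the Hilbert polynomials of those nonempty proper subschemes of geometric fibers of $V\to\U_\Q$ whose ideal $\mathcal I$ satisfies
\begin{equation}\label{eq:nadel}
H^i(\mathcal I\otimes L^j)=0\qquad\text{for all }i>0,\ j>d/\gamma .
\end{equation}
They are finite in number, since $0\le\chi(\mathcal I\otimes L^j)\le h^0(L^j)$ for these $j$. Let $\mathcal H\to\U_\Q$ be the corresponding projective Hilbert scheme, with a relatively ample line bundle $M$.

For a geometric point $\Xi$ of $\mathcal H$ above $u$, the map $V_u\to\mathcal H_u$, $y\mapsto\Xi-y$, is not constant. The pullback of $M$ thus defines a nonzero homomorphism $\phi(\Xi):V_u\to V_u^t$. We obtain a morphism $\mathcal H\to\underline{\Hom}(V,V^t)$. Its image $\mathcal T$ is proper and unramified over $\U_\Q$, hence finite.

Call a homomorphism $A\times A^\flat\to A^t\times A^{\flat t}$ \emph{good} if it is diagonal and one of its two entries is an isogeny. This condition is open and closed on $\mathcal T$, and the isogenies which occur have bounded degree. Every nonzero homomorphism over $\Omega(t)$ is good. So the remaining part $\mathcal T'$ of $\mathcal T$ has no point over $\Omega(t)$. In other words, over $\Omega$ it has no irreducible component of degree one over the $t$-line. By spreading out these components, we find a dense open subset $S'\subset S$ such that $\mathcal T'_s$ has no point over $\kbar(t)$ for $s\in S'(\kbar)$.

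Now let $s\in S'(k)$. We must show that $[P]=0$ in $H^1(k(t),A)$. This class is killed by $\ell$, so we may replace $\alpha$ by the multiple given by Lemma~\ref{lem:schwarz} for $\rho=N^{-C_2}$. That lemma applies when $\ell>N^C$.

On the generic fiber of $Q$, let $\Xi$ be the subscheme defined by the multiplier ideal of the $\Q$-divisor $\frac{d}{\gamma D}\divisor(F)$. It is a proper subscheme defined over $k(t)$. By Lemma~\ref{lem:mult} the divisor has a point of multiplicity at least $d$, so $\Xi$ is not empty \cite[Proposition~9.3.2]{Laz}. The divisor is numerically equivalent to $(d/\gamma)L$. By Nadel's vanishing theorem \cite[Theorem~9.4.8]{Laz}, the translates $\Xi-x\subset V$, for $x\in Q$, satisfy \eqref{eq:nadel}.

Pulling $M$ back by $x\mapsto\Xi-x$, we get a line bundle on $Q$ over $k(t)$. Let $M_x$ be its pullback to $V$ by $y\mapsto x+y$. The associated homomorphism $\phi=\phi(\Xi-x)$ does not depend on $x$. It is therefore defined over $k(t)$, and so it is good. The morphism
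$$
Q\longrightarrow V^t,\qquad x\longmapsto M_x\otimes[-1]^*M_x^{-1},
$$
is defined over $k(t)$ and is equivariant for $2\phi$. Hence $(2\phi)_*[Q]=0$. Since $\phi$ is good, $[P]$ or $[P^\flat]$ is killed by a bounded nonzero integer. Both classes are killed by $\ell$, and an automorphism of $k(t)$ takes one to the other. Thus $[P]=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:orbit}}

The field $k$ is generated by the algebraic integers $Ny_j(s)$, so $|\disc k|\le N^C$. In particular we may assume that $\ell$ is unramified in $k$. Let $x$ be an element with at most $\ell-2$ conjugates, let $M_x$ be their span, and let $G$ be the image of $G_k$ in $\mathrm{GL}(M_x)$. The group $G$ permutes the conjugates faithfully, so its order is prime to $\ell$. We shall show that this order is bounded.

By \eqref{eq:summand}, $M_x$ is a subquotient of $H^2(X_{\kbar},\mu_\ell)$. So it has bounded dimension and is unramified outside $N\ell$. The integral cohomology of $X_s$ does not depend on $s$. For $\ell>C$, it follows that $H^2(X_{\kbar},\mu_\ell)$ is the reduction of a lattice in $\mathbb H=H^2(X_{\kbar},\Q_\ell(1))$.

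\emph{Places above $\ell$.} An inertia group $I$ at such a place acts on $M_x$ tamely, hence diagonalizably over $\overline\F_\ell$. The surface has good reduction and $\ell$ is unramified. By Serre's tame inertia conjecture, proved in \cite{FM} and \cite[Th\'eor\`eme~1.2]{Car}, the characters of $I$ occurring in $H^2(X_{\kbar},\mu_\ell)$ have the form
$$
\vartheta^{\,a},\qquad a=a_0+a_1\ell+\dots+a_{r-1}\ell^{r-1},\qquad a_i\in\{-1,0,1\},
$$
where $\vartheta$ is a fundamental character, of order $\ell^r-1$. Since $|a|\le(\ell^r-1)/(\ell-1)$, such a character is trivial or has order at least $\ell-1$. Each conjugate of $x$ has an $I$-orbit of size at most $\ell-2$, so it is fixed by $I$. Thus $M_x$ is unramified at $\ell$.

\emph{Places above $N$.} Let $\sigma$ belong to an inertia group at such a place. Its eigenvalues on $\mathbb H$ are roots of unity, by Grothendieck's monodromy theorem. The alternating trace of each power of $\sigma$ on the cohomology of $X_{\kbar}$ is an integer \cite{Och}, and $X$ has no odd rational cohomology. So the characteristic polynomial of $\sigma$ on $\mathbb H$ has rational coefficients. Its roots are therefore killed by a bounded integer $e$, independent of $\sigma$ and of the place.

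\emph{Class field theory.} Since $|G|$ is prime to $\ell$, Jordan's theorem provides an abelian normal subgroup $G_1\subset G$ of bounded index. Its fixed field $k_1$ has bounded degree and is unramified over $k$ outside $N$. Hence $|\disc k_1|\le N^C$. Let $\chi:G_1\to\overline\F_\ell^\times$ be a character occurring in $M_x$. By the above, $\chi^e$ is a character of the narrow class group of $k_1$.

By Linnik's theorem for number fields \cite{Wei}, each narrow ray class of $k_1$ modulo $\mathfrak m$ contains a prime of norm at most $(2|\disc k_1|\Nm\mathfrak m)^C$. Applying this twice, we find in each narrow class two primes $\mathfrak p,\mathfrak q$ of norm at most $N^C$, prime to $N$, with different residue characteristics.

The common value $\chi^e(\mathfrak p)=\chi^e(\mathfrak q)$ is the reduction of eigenvalues $a_{\mathfrak p}$ and $a_{\mathfrak q}$ of the $e$-th powers of the two Frobenius elements on $\mathbb H$. By the Weil conjectures, $a_{\mathfrak p}$ has bounded degree, all its conjugates have modulus $1$, and $(\Nm\mathfrak p)^ea_{\mathfrak p}$ is an algebraic integer. The same holds for $\mathfrak q$. The algebraic integer $(\Nm\mathfrak{pq})^e(a_{\mathfrak p}-a_{\mathfrak q})$ is divisible by a prime above $\ell$, and its norm has absolute value at most $N^C<\ell$. So $a_{\mathfrak p}=a_{\mathfrak q}$. This number has two coprime denominators, so it is an algebraic integer. By Kronecker's theorem it is a root of unity, necessarily of bounded order.

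It follows that $\chi$ has bounded order. As $G_1$ is diagonalizable and $M_x$ has bounded dimension, the orders of $G_1$ and $G$ are bounded. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

(i) By \S\ref{ss:red}, we must prove $(\mathrm P_\ell)$ over $k'$ in the setting described there, for $s$ in a dense open subset and $\ell>N^C$. Let $\alpha\in H^1(\PP^1_{k'},\A[\ell])$. Its image over $\kbar$ has at most $\ell-2$ conjugates over $k$. By Proposition~\ref{prop:orbit} and \eqref{eq:inv}, $\alpha$ comes from an intermediate field $k\subset k''\subset k'$ whose degree over $\Q$ is at most some $n'$ depending only on the family and $n$. Apply Proposition~\ref{prop:bounded} with $n'$ in place of $n$. It shows that $\alpha$ vanishes in $H^1(k''(t),A)$, hence in $H^1(k'(t),A)$.

(ii) Let $k=\Q(i)$, let $E$ be the curve $y^2=x^3-x$, and let $A$ be its twist $(t^3-t)y^2=x^3-x$ over $k(t)$. This twist has zero trace. For any extension $k'/k$, the group $A(k'(t))$ consists of the odd morphisms $E\to E$, so it has rank $2$.

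Let $\ell\equiv1\pmod4$. The direct image of $E[\ell]$ under the double cover $E\to\PP^1$ is $E[\ell]\oplus\A[\ell]$. Therefore
$$
H^1(\PP^1_{\kbar},\A[\ell])\simeq H^1(E_{\kbar},E[\ell])\simeq\End(E[\ell]).
$$
The group $G_k$ acts on $E[\ell]$ through a sum of two characters $\chi_1,\chi_2$ with values in $\F_\ell^\times$. The field $k'$ cut out by $\chi_1/\chi_2$ has degree at most $\ell-1$ over $k$, and $G_{k'}$ acts trivially on $\End(E[\ell])$. So $H^1(\PP^1_{k'},\A[\ell])$ has dimension $4$, and \eqref{eq:exact} fails for each of these infinitely many primes. \qed

\begin{remark}\label{rem:tate}
Suppose that \eqref{eq:exact} holds over $k$, that $\Phi/\ell\Phi=0$, and that $A(\kbar(B))[\ell]=0$. Then $\varprojlim H^1(B_{\kbar},\A[\ell^j])$ is a free $\Z_\ell$-module whose reduction embeds in $H^1(B_{\kbar},\A[\ell])$. Its Galois invariants thus have rank at most $\rk_\Z A(k(B))$, and are spanned over $\Q_\ell$ by classes of rational points. When $A$ is the Jacobian of a fibered surface, this is the $\ell$-adic Tate conjecture for divisors on that surface.
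\end{remark}

\end{document}
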